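# The codimension of the rank strata of the theta-null divisor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\theta_{\rm null}^h\subset\mathcal A_g$ be the locus where some even theta constant vanishes and the Hessian of the corresponding theta function has rank at most $h$. Grushevsky and Salvati Manni showed that $\theta_{\rm null}^{g-1}$ has codimension two. We prove that
$$\operatorname{codim}\theta_{\rm null}^h=\min\Big\{1+\tbinom{g-h+1}{2},\ g-1\Big\}\qquad(2\le h\le g).$$
We also show that the Jacobians with a vanishing theta-null form a component of $\theta^3_{\rm null}$ in every genus. Our method further shows that triple points of theta divisors occur in codimension exactly $g$, and proves the lower bound conjectured by Ciliberto and van der Geer for the codimension of the Andreotti–Mayer loci.

## 1. Introduction

We work over $\mathbb C$, with $g\ge3$. Let $\pi:\mathbb H_g\to\mathcal A_g$ be the map from Siegel space to the moduli space of principally polarized abelian varieties (ppavs). The codimension of a reducible variety is the least codimension of its components.

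For an even characteristic $\epsilon$, put
$$T^h_\epsilon=\Big\{\tau\in\mathbb H_g:\ \theta[\epsilon](\tau,0)=0,\ \ \operatorname{rk}\big(\partial_i\partial_j\theta[\epsilon](\tau,0)\big)\le h\Big\},\qquad \theta^h_{\rm null}=\pi\Big(\bigcup_\epsilon T^h_\epsilon\Big),$$
where $\partial_i=\partial/\partial z_i$. Thus $\theta^g_{\rm null}$ is the theta-null divisor $\theta_{\rm null}$. Symmetric matrices of rank at most $h$ have codimension $\binom{g-h+1}2$. Hence every component of $\theta^h_{\rm null}$ has codimension at most
$$e_h:=1+\binom{g-h+1}{2}.$$

We also use the following loci in $\mathcal A_g$:

- $\mathcal J_g$, the Jacobians of smooth curves;
- $N_k$, the Andreotti–Mayer locus, where $\dim\operatorname{Sing}\Theta\ge k$;
- $G_k$, where the points of multiplicity at least three on $\Theta$ form a set of dimension at least $k$;
- $(\partial\theta)_{\rm null}\subset G_0$, where the gradient of some odd theta function vanishes at $z=0$.

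### Previous results

**The stratum $h=g-1$.** The main theorem of [GS1] (see also Debarre [Deb]) is that $\theta^{g-1}_{\rm null}\subsetneq\theta_{\rm null}$. Equivalently, $\theta_{\rm null}^{g-1}$ has pure codimension $2$. This locus is studied further in [FGSV]. I know of no determination of the codimension of a deeper stratum for general $g$.

**The stratum $h=3$.** By Kempf's theorem [Ke], $\mathcal J_g\cap\theta_{\rm null}\subset\theta^3_{\rm null}$. Grushevsky and Salvati Manni [GS2] asked whether its closure is a component of $\theta_{\rm null}^3$. For $g=4$ they proved equality, as conjectured by H. Farkas; another proof is in [SV]. Agostini and Chua [AC] answered the question for $g=5$.

**Triple points.** Conjecture 1 of [GS3] states that $\operatorname{codim}(\partial\theta)_{\rm null}=\operatorname{codim}G_0=g$. For $(\partial\theta)_{\rm null}$ this is known when $g\le5$ (see [GH]), and for certain components through products of elliptic curves [GS4]. Ciliberto and van der Geer [CG2] proved $\operatorname{codim}G_k\ge k+3$. They obtained the bound $g$ for triple points whose projectivized tangent cone is not a cone.

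**Andreotti–Mayer loci.** Ciliberto and van der Geer [CG1, CG2] proved lower bounds linear in $k$, such as $\operatorname{codim}N_k\ge k+2$ for $1\le k\le g-3$. For components whose general member has endomorphism ring $\mathbb Z$, they conjectured the bound $\binom{k+2}2$, with equality only for the Jacobian and hyperelliptic loci [CG2, Conjecture 1.1]. They proved the case $k=1$. The case $k=g-3$ follows from the recent characterization of hyperelliptic Jacobians by Meng–Popa [MP] and Huang–Jiang [HJ].

### New results

**Theorem A.**

1. For $2\le h\le g$ we have $\operatorname{codim}\theta^h_{\rm null}=\min\{e_h,\,g-1\}$. In particular, $\theta^h_{\rm null}$ has pure codimension $e_h$ if and only if $e_h\le g-1$.
2. Let $1\le h\le g$. Let $Z$ be an irreducible component of $\theta_{\rm null}^h$ that contains a ppav with endomorphism ring $\mathbb Z$ and is not contained in $\theta^0_{\rm null}$. Then $\operatorname{codim}Z=e_h$.
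3. Such a component exists for every $3\le h\le g$, and
$$\theta^1_{\rm null}\subsetneq\theta^2_{\rm null}\subsetneq\dots\subsetneq\theta^{g-1}_{\rm null}\subsetneq\theta_{\rm null}.$$

The main theorem of [GS1] is the last of these inclusions.

**Theorem B.** For every $g\ge4$, the closure of $\mathcal J_g\cap\theta_{\rm null}$ is an irreducible component of $\theta^3_{\rm null}$.

More precisely, let $C$ be a smooth curve of genus $g\geq4$ with a base-point-free theta characteristic $\kappa$ such that $h^0(\kappa)=2$. Let $\tau_0$ be a period matrix of $C$, and let $\epsilon$ be the characteristic of $\kappa$. There are local coordinates
$$(t,S,u)\in\mathbb C\times\operatorname{Sym}_{g-3}\times\mathbb C^{3g-4}$$
on $\mathbb H_g$, centered at $\tau_0$, in which
$$T^h_\epsilon=\{t=0,\ \operatorname{rk}S\le h-3\}\qquad(3\le h\le g).$$
This equality respects the scheme structures given by minors. Near $\tau_0$, every point of $T^3_\epsilon$ is the period matrix of a curve.

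Here $\operatorname{Sym}_r$ denotes the space of complex symmetric $r\times r$ matrices.

**Theorem C.**

1. The locus $G_0$ has codimension $g$, and $(\partial\theta)_{\rm null}$ has pure codimension $g$.
2. Let $Z\subset\mathcal A_g$ be an irreducible closed subvariety containing a ppav with endomorphism ring $\mathbb Z$, and let $k\ge0$. If $Z\subset N_k$, then $\operatorname{codim}Z\ge\binom{k+2}2$. If $Z\subset G_k$, then $\operatorname{codim}Z\ge g+\binom{k+1}2$.

This proves Conjecture 1 of [GS3], and the inequality in Conjecture 1.1 of [CG2], for all $g$ and $k$. We do not classify the cases of equality in the latter. For $h\le1$ we prove only $\operatorname{codim}\theta_{\rm null}^h\ge g$; the value conjectured in [GS3] for $h=0$ is $2g-2$.

### Method

Theorems A and C rest on Theorem 3.1, which does not involve theta functions. It says that a general conormal space of a Hodge generic subvariety of $\mathcal A_g$ meets each rank stratum of quadrics in the expected dimension. The proof combines a symplectic dimension count with the Ax–Schanuel theorem of Mok, Pila and Tsimerman [MPT].

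The count is modeled on the one behind the semismallness of Springer maps. Ax–Schanuel was used in a similar way to control the rank of the Betti map in [ACZ, Ga], and was applied to subvarieties of $\mathcal A_g$ in [GMST]. The idea that singular points of $\Theta$ give conormal quadrics is due to Andreotti and Mayer [AM]. Our use of polar quadrics and of the Gauss map of the singular locus follows [CG1, CG2].

Theorem B is proved by a direct computation that does not use Ax–Schanuel.

## 2. Preliminaries

### 2.1. Conventions

Put $n=\binom{g+1}2=\dim\mathcal A_g$. We identify the tangent and cotangent spaces of $\mathbb H_g$ with $\operatorname{Sym}_g$, using the pairing $\operatorname{tr}(Q\dot\tau)$. A covector $Q$ at $\tau$ is viewed as a quadratic form on $\mathbb C^g=T_0A_\tau$. The group $\operatorname{Sp}_{2g}(\mathbb R)$ acts on covectors by linear changes of variables.

Every theta function with characteristic, and each of its $z$-derivatives, satisfies the heat equation
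$$d_\tau\theta(\dot\tau)=\frac1{4\pi \sqrt{-1}}\sum_{i,j}\dot\tau_{ij}\,\partial_i\partial_j\theta. \tag{1}$$

Let $Z\subset\mathcal A_g$ be an irreducible closed subvariety of codimension $c$. The map $\pi$ is locally a quotient by a finite group, so $\pi^{-1}(Z)$ has pure dimension $n-c$. Let $\widetilde Z$ be its smooth locus. For $\tau\in\widetilde Z$, the conormal space is
$$\mathcal C_\tau=\{Q\in\operatorname{Sym}_g:\ \operatorname{tr}(Q\dot\tau)=0\text{ for all }\dot\tau\in T_\tau\widetilde Z\}.$$
It has dimension $c$. Let $\mathcal C^k_\tau\subset\mathcal C_\tau$ be the set of matrices of corank exactly $k$.

"Almost every $\tau$" means every $\tau\in\widetilde Z$ outside a set of measure zero. We use Sard's theorem in the following form.

**(S)** A locally closed analytic subset of $\widetilde Z\times\mathbb C^r$ is a countable disjoint union of connected complex manifolds, called strata. For almost every $\tau$, the projection of each stratum to $\widetilde Z$ is a submersion at each of its points over $\tau$.

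### 2.2. Ax–Schanuel

A ppav is *Hodge generic* if its Mumford–Tate group is $\operatorname{GSp}_{2g}$. It then has endomorphism ring $\mathbb Z$, so it is simple. The remaining points of $\mathcal A_g$ form the union of the countably many proper special subvarieties. We call $Z$ Hodge generic if it contains a Hodge generic point. In that case almost every $\tau\in\widetilde Z$ is Hodge generic.

A weakly special subvariety comes from a Shimura subdatum $(\mathbf H,X)$ and a splitting $(\mathbf H_1,X_1)\times(\mathbf H_2,X_2)$ of its adjoint datum. It is the image of a connected component of some $X_1\times\{x_2\}$; see [Mo]. If it contains a Hodge generic point, then $\mathbf H=\operatorname{GSp}_{2g}$, whose adjoint group is simple. Hence a weakly special subvariety through a Hodge generic point is either that point or all of $\mathcal A_g$.

**Theorem** ([MPT, Theorem 1.1]). Let $D\subset\mathbb H_g\times\mathcal A_g$ be the graph of $\pi$. Let $W\subset\mathbb H_g\times\mathcal A_g$ be an irreducible algebraic subvariety, and let $U$ be an irreducible component of $W\cap D$. If $\dim U>\dim W-n$, then the projection of $U$ to $\mathcal A_g$ lies in a proper weakly special subvariety.

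Here "algebraic" refers to the compact dual of $\mathbb H_g$, of which $\operatorname{Sym}_g$ is an affine chart.

**Lemma 2.1.** Let $Z$ have codimension $c$, and let $L\subset\operatorname{Sym}_g$ be an affine-linear subspace. Let $F\subset L\cap\pi^{-1}(Z)$ be a connected locally closed complex submanifold of positive dimension that contains a Hodge generic point. Then $\dim F\le\dim L-c$.

*Proof.* The set $L\cap\mathbb H_g$ is convex, so $W=(L\cap\mathbb H_g)\times Z$ is irreducible. It satisfies $\dim W-n=\dim L-c$. Let $U$ be a component of $W\cap D$ containing the graph of $\pi|_F$. The projection of $U$ has positive dimension and contains a Hodge generic point, so it lies in no proper weakly special subvariety. Therefore $\dim F\le\dim U\le\dim L-c$. ∎

### 2.3. Subvarieties that are not Hodge generic

**Lemma 2.2.** Suppose that $Z$ is not Hodge generic.

(a) If $Z$ contains a ppav with endomorphism ring $\mathbb Z$, then $\dim Z\le g-1$.

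(b) In all cases $\operatorname{codim}Z\ge g-1$. If equality holds, then for every $\tau\in\widetilde Z$ there are linear coordinates $y_1,\dots,y_g$ on $\mathbb C^g$ in which $\mathcal C_\tau=\langle y_1y_2,\dots,y_1y_g\rangle$.

*Proof.* (a) Let $Z'\supset Z$ be a proper special subvariety, with generic Mumford–Tate group $\mathbf M\ne\operatorname{GSp}_{2g}$. The generic endomorphism ring of $Z'$ embeds in that of each of its members, so it is $\mathbb Z$. Hence $V=\mathbb Q^{2g}$ is an absolutely irreducible representation of $\mathbf M$.

We use the standard structure theory of such groups ([Del, §1.3], [Pi, §4]). Write
$$\operatorname{Lie}(\mathbf M^{\rm der})_{\mathbb C}=\mathfrak g_1\oplus\dots\oplus\mathfrak g_s,\qquad V_{\mathbb C}=V_1\otimes\dots\otimes V_s,$$
with each $\mathfrak g_i$ simple. The pairs $(\mathfrak g_i,V_i)$ are Galois conjugate, and each $V_i$ is a minuscule representation of a classical Lie algebra. The Hodge cocharacter is nontrivial on exactly one factor, say $\mathfrak g_1$, and it has two weights on $V_1$. Thus $\dim Z'=\dim\mathfrak g_1^{-1,1}$ is the dimension of an irreducible Hermitian symmetric space of type $\mathfrak g_1$.

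Since $V$ is symplectic, $s$ is odd and $V_1$ is symplectic. Write $\dim V_1=2a$. The space $\mathfrak g_1^{-1,1}$ embeds in the space of maps from one weight space of $V_1$ to the other, so $\dim Z'\le a^2$. If $s\ge3$, then $g\ge4a^3$ and we are done.

Suppose $s=1$. The standard representation of $\mathfrak{sp}_{2g}$ is excluded, because $\mathbf M\neq\operatorname{GSp}_{2g}$. The remaining symplectic minuscule representations of classical Lie algebras are listed below [Bo, Ch. VIII, §7]. The last column gives the largest dimension of a Hermitian symmetric space of the given type.

| $(\mathfrak g_1,V_1)$ | range | $2g$ | bound for $\dim Z'$ |
|---|---|---|---|
| $A_{2r-1}$, $\wedge^r$ | $r\ge3$ odd | $\binom{2r}r$ | $r^2$ |
| $B_r$, spin | $r\ge5$, $r\equiv1,2 \pmod 4$ | $2^r$ | $2r-1$ |
| $D_r$, half-spin | $r\ge6$, $r\equiv2\pmod 4$ | $2^{r-1}$ | $\binom r2$ |

In each row the last entry is at most $g-1$.

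(b) Since $n-(g-1)>g-1$, part (a) lets us assume that $\operatorname{End}(A_\tau)\neq\mathbb Z$ for every $\tau\in\widetilde Z$. Let $\dagger$ be the Rosati involution. Each $A_\tau$ has an endomorphism $\phi$ of one of two kinds:

- (i) $\phi^\dagger=\phi$ and $\phi\notin\mathbb Z$;
- (ii) $\phi^\dagger=-\phi$ and $\phi^2$ is a negative integer.

Indeed, if there is none of kind (i), take $\phi=\psi-\psi^\dagger$ for any endomorphism $\psi\notin\mathbb Z$.

View $\mathbb H_g$ as the space of complex structures on $\mathbb R^{2g}$ compatible with the symplectic form, and view $\phi$ as an integer matrix. Let $\mathbb H_\phi$ be the set of those complex structures that commute with $\phi$.

In case (i), $\phi$ splits $\mathbb R^{2g}$ into at least two symplectically orthogonal eigenspaces. So $\mathbb H_\phi$ lies in an $\operatorname{Sp}_{2g}(\mathbb R)$-translate of $\mathbb H_a\times\mathbb H_{g-a}$ for some $1\le a\le g/2$. This has codimension $a(g-a)\ge g-1$, with equality only for $a=1$.

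In case (ii), $\mathbb H_\phi$ is the symmetric domain of a group $U(p,q)$ with $p+q=g$. Its codimension is $n-pq\ge n-g^2/4\ge g$.

There are countably many $\phi$. By Baire's theorem, each connected component of $\widetilde Z$ lies in one of these submanifolds. So $\operatorname{codim}Z\ge g-1$. If equality holds, each component is open in a translate of $\mathbb H_1\times\mathbb H_{g-1}$, whose conormal spaces have the stated form. ∎

## 3. The ranks of conormal quadrics

**Theorem 3.1.** Let $Z\subset\mathcal A_g$ be a Hodge generic irreducible closed subvariety of codimension $c$. For almost every $\tau\in\widetilde Z$ and every $0\le k\le g-1$, the set $\mathcal C_\tau^k$ is either empty or satisfies
$$\dim\mathcal C^k_\tau=c-\binom{k+1}2 .$$

*Proof.* The inequality $\ge$ holds because matrices of corank $k$ form a submanifold of $\operatorname{Sym}_g$ of codimension $\binom{k+1}2$.

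For the other inequality, apply (S) to $\{(\tau,Q):Q\in\mathcal C^k_\tau\}$. Take $\tau$ as in (S) with $\mathcal C^k_\tau\neq\emptyset$, and put $d=\dim\mathcal C_\tau^k$. The set $\mathcal C^k_\tau$ consists of nonzero matrices and is stable under scaling, so $d\ge1$. Suppose for contradiction that
$$\delta:=d+\binom{k+1}2-c>0 .$$
Some stratum has a fiber of dimension $d$ over $\tau$. Let $\Lambda$ be the open subset of this stratum where the projection to $\widetilde Z$ is a submersion. Then $\dim\Lambda=n-c+d$.

*Step 1: factor the quadrics.* Put $h=g-k\ge1$. Consider the map $P\mapsto PP^t$ from $g\times h$ matrices of rank $h$ to symmetric matrices of rank $h$. It is an equivariant map of homogeneous spaces for $\operatorname{GL}_g$, so it is a surjective submersion. Its fibers are copies of $O_h(\mathbb C)$, of dimension $\binom h2$. Hence
$$\widehat\Lambda=\{(\tau,P):(\tau,PP^t)\in\Lambda\}$$
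is a complex manifold, and its projection to $\widetilde Z$ is a submersion. Since $n+\binom h2=gh+\binom{k+1}2$, we have
$$\dim\widehat\Lambda=n-c+d+\binom h2=gh+\delta .$$

*Step 2: an isotropic map.* On the space $\mathbb C^{2gh}$ of pairs $(P,R)$ of $g\times h$ matrices, consider the one-form $\lambda=\operatorname{tr}(P^t\,dR-R^t\,dP)$. Its differential $d\lambda=2\sum dP_{ia}\wedge dR_{ia}$ is a symplectic form. Define
$$\mu:\widehat\Lambda\to\mathbb C^{2gh},\qquad\mu(\tau,P)=(P,\tau P).$$
Because $\tau$ is symmetric and $PP^t$ is conormal to $\widetilde Z$,
$$\mu^*\lambda=\operatorname{tr}\big(P^t\,d\tau\,P+P^t\tau\,dP-P^t\tau\,dP\big)=\operatorname{tr}(PP^t\,d\tau)=0 .$$
Thus $\mu^*d\lambda=0$. The image of $d\mu$ is therefore isotropic at every point, and $\operatorname{rk}d\mu\le gh$.

*Step 3: the fibers are too large.* The set where $d\mu$ attains its largest rank is open and nonempty, and so is its image in $\widetilde Z$. We can therefore choose a point $(\tau_0,P_0)$ in this set with $\tau_0$ Hodge generic. By the constant rank theorem, the fiber of $\mu$ through this point is locally a connected manifold $F$ with $\dim F\ge\delta>0$.

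On $F$ we have $P=P_0$ and $\tau P_0=\tau_0P_0$. So the projection $(\tau,P)\mapsto\tau$ embeds $F$ in $L\cap\widetilde Z$, where
$$L=\{\tau\in\operatorname{Sym}_g:(\tau-\tau_0)P_0=0\}.$$
This is an affine-linear space of dimension $\binom{k+1}2$. Lemma 2.1 gives
$$\delta\le\dim F\le\binom{k+1}2-c=\delta-d,$$
which contradicts $d\ge1$. ∎

## 4. Singular points of theta divisors

Let $\theta$ be Riemann's theta function. Suppose that $\theta(\tau,\cdot)$ has multiplicity exactly $m\ge2$ at $x\in\mathbb C^g$, and let $f$ be the degree $m$ term of its Taylor series at $x$. For $v\in\mathbb C^g$, put
$$H(x,v)=\big(\partial_v^{\,m-2}\partial_i\partial_j\theta(\tau,x)\big)_{i,j}=(m-2)!\,\big(\partial_i\partial_jf(v)\big)_{i,j}. \tag{2}$$
This matrix is nonzero for general $v$. For $m=2$ it is the Hessian of $\theta$ at $x$, which we write as $H(x)$.

The next lemma is essentially contained in [AM] and [CG2].

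**Lemma 4.1.** Let $Z\subset\mathcal A_g$ be any irreducible closed subvariety. For almost every $\tau\in\widetilde Z$, we have $H(x,v)\in\mathcal C_\tau$ for all singular points $x$ of $\Theta_\tau$ and all $v$.

*Proof.* For each $m\geq2$, apply (S) to the set $Y_m\subset\widetilde Z\times\mathbb C^g$ of pairs $(\tau,x)$ where the multiplicity is exactly $m$. For almost every $\tau$ and every $(\tau,x)\in Y_m$, each $\dot\tau\in T_\tau\widetilde Z$ then lifts to a vector $(\dot\tau,\dot x)$ tangent to the stratum through $(\tau,x)$.

The function $\partial_v^{m-2}\theta$ vanishes on $Y_m$, and so do its first $z$-derivatives. Differentiating it along $(\dot\tau,\dot x)$ and using (1) gives $\operatorname{tr}(H(x,v)\dot\tau)=0$. ∎

**Proposition 4.2.** Let $Z$ be Hodge generic of codimension $c$. The following hold for almost every $\tau\in\widetilde Z$.

(a) If $\Theta_\tau$ has a point of multiplicity exactly two whose Hessian has corank $k$, then $c\ge1+\binom{k+1}2$.

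(b) Let $\Sigma\subset\operatorname{Sing}\Theta_\tau$ be an irreducible closed subvariety of dimension $l\geq 0$. Let $m$ be the multiplicity of $\Theta_\tau$ at a general point of $\Sigma$. Then
$$c\ge\binom{l+2}2\quad\text{if }m=2,\qquad\qquad c\ge g+\binom{l+1}2\quad\text{if }m\ge3 .$$

*Proof.* Take $\tau$ Hodge generic and satisfying the conclusions of Theorem 3.1 and Lemma 4.1. Then
$$c=\binom{k+1}2+\dim\mathcal C_\tau^k\qquad\text{whenever }k<g\text{ and }\mathcal C^k_\tau\ne\emptyset. \tag{3}$$

(a) The nonzero multiples of the Hessian lie in $\mathcal C^k_\tau$, so $\dim\mathcal C_\tau^k\geq1$. Now apply (3).

(b) Since $A_\tau$ is simple and $\Sigma\ne A_\tau$, the stabilizer of $\Sigma$ under translation is finite. The Gauss map $x\mapsto T_x\Sigma\in\operatorname{Gr}(l,g)$ of a subvariety with finite stabilizer is generically finite onto its image ([GrH, §4], [Ab]). We can therefore choose a small nonempty analytic open subset $\Sigma^\circ$ of the smooth locus of $\Sigma$ on which the Gauss map is injective and the multiplicity equals $m$. We lift $\Sigma^\circ$ to $\mathbb C^g$.

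The functions $\partial_v^{m-2}\partial_i\theta$ vanish on $\Sigma^\circ$. Differentiating them along $\Sigma^\circ$ gives
$$T_x\Sigma\subset\ker H(x,v).$$
Let $k$ be the least corank of $H$ on $\Sigma^\circ\times\mathbb C^g$, attained at $(x_0,v_0)$. Then $l\le k\le g-1$, and $H$ maps a neighborhood of $(x_0,v_0)$ into $\mathcal C^k_\tau$. On this neighborhood we have the following fact.

$(*)$ If $k=l$, then $\ker H(x,v)=T_x\Sigma$. Hence any nonzero multiple of $H(x,v)$ determines $x$.

*The case $m=2$.* If $k>l$, then (3) gives $c>\binom{l+2}2$. If $k=l$, then by $(*)$ the map $(x,t)\mapsto tH(x)$ is injective for $x$ near $x_0$ and $t\in\mathbb C^*$. So $\dim\mathcal C^l_\tau\ge l+1$, and (3) gives
$$c\ge\binom{l+1}2+l+1=\binom{l+2}2.$$

*The case $m\ge3$.* Let $H'(w)$ be the derivative of $v\mapsto H(x_0,v)$ at $v_0$ in the direction $w$. By (2),
$$H'(w)\,v_0=(m-2)\,H(x_0,v_0)\,w .$$
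Let $E$ be a linear complement to $\ker H(x_0,v_0)$. The displayed identity shows that $H'$ is injective on $E$. Hence $\dim\mathcal C_\tau^k\ge\dim E=g-k$, and (3) gives $c\ge g+\binom k2$. This proves the claim if $k>l$.

Suppose $k=l$. The manifold $\Sigma^\circ\times(v_0+E)$ has dimension $g$. On it, the map $(x,v)\mapsto(x,H(x,v))$ is an immersion at $(x_0,v_0)$, so it is injective nearby. By $(*)$, the map $H$ itself is injective there. Thus $\dim\mathcal C^l_\tau\ge g$, and (3) gives $c\ge g+\binom{l+1}2$. ∎

**Lemma 4.3.** Suppose that $Z$ is not Hodge generic and has codimension $g-1$. For almost every $\tau\in\widetilde Z$, every singular point of $\Theta_\tau$ is a double point whose Hessian has rank two.

*Proof.* Use the coordinates of Lemma 2.2(b). By Lemma 4.1 and (2), the leading form $f$ at a singular point satisfies $\partial_{y_1}^2f=0$ and $\partial_{y_i}\partial_{y_j}f=0$ for all $i,j\ge2$. So $f$ has degree at most one in $y_1$, and degree at most one in $(y_2,\dots,y_g)$. Since $\deg f\ge2$, it follows that $f=y_1\,\ell(y_2,\dots,y_g)$ for a nonzero linear form $\ell$. ∎

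## 5. Proofs of Theorems A and C

**Proof of Theorem C.** (1) Let $Z$ be a component of $G_0$. If $Z$ is Hodge generic, Proposition 4.2(b) with $l=0$ gives $\operatorname{codim}Z\ge g$. Otherwise Lemma 2.2(b) gives $\operatorname{codim}Z\ge g-1$, and Lemma 4.3 excludes equality.

The locus $(\partial\theta)_{\rm null}\subset G_0$ is nonempty. Indeed, it contains $\mathcal A_1\times\mathcal A_1\times\mathcal A_{g-2}$, as one sees by multiplying three odd theta functions. For each odd characteristic it is defined in $\mathbb H_g$ by $g$ equations, so all its components have codimension at most $g$. Both assertions follow.

(2) Theta divisors are reduced, so their singular loci have dimension at most $g-2$. In particular $k\le g-2$.

If $Z$ is Hodge generic, apply Proposition 4.2(b) to a subvariety $\Sigma$ of dimension $l\ge k$ in the singular locus, or in the locus of multiplicity at least three. Both bounds follow, since $g+\binom{l+1}2\ge\binom{l+2}2$.

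Otherwise Lemma 2.2(a) gives
$$\operatorname{codim}Z\ge n-(g-1)=g+\binom{g-1}2\ge g+\binom{k+1}2\ge\binom{k+2}2 .\qquad ∎$$

We will use the following results of Teixidor i Bigas [T1, T2].

**(T)** The curves of genus $g\geq3$ with a vanishing even theta constant form an irreducible divisor in $\mathcal M_g$. A general such curve has exactly one effective even theta characteristic. This theta characteristic has $h^0=2$ and no base points.

In particular, $\mathcal J_g\cap\theta_{\rm null}$ is irreducible of dimension $3g-4$. By the Riemann–Kempf theorem [Ke], it is contained in $\theta^3_{\rm null}$ but not in $\theta_{\rm null}^0$.

**Proof of Theorem A.** Up to a unit, $\theta[\epsilon]$ is the translate of $\theta$ by a point of order two. So for each member of $\theta^h_{\rm null}$, the theta divisor has a singular point whose Hessian has corank at least $g-h$. Outside $\theta^0_{\rm null}$, this point has multiplicity exactly two. Recall also that every component of $\theta^h_{\rm null}$ has codimension at most $e_h$.

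We prove (2) first. If $Z$ is Hodge generic, Proposition 4.2(a) gives $\operatorname{codim}Z\ge e_h$. Otherwise Lemma 2.2(a) gives $\operatorname{codim}Z\ge n-(g-1)=e_1\ge e_h$.

(1) Let $Z$ be a component of $\theta^h_{\rm null}$. There are three cases.

- If $Z$ is not Hodge generic, then $\operatorname{codim}Z\ge g-1$ by Lemma 2.2(b).
- If $Z\subset\theta^0_{\rm null}$, then $Z\subset G_0$, so $\operatorname{codim}Z\ge g$ by Theorem C.
- Otherwise $\operatorname{codim}Z=e_h$ by part (2).

Thus $\operatorname{codim}\theta^h_{\rm null}\ge\min\{e_h,g-1\}$.

Conversely, a product of two odd theta functions is even, vanishes at the origin, and has Hessian of rank at most two there. So $\theta_{\rm null}^2$ contains $\mathcal A_1\times\mathcal A_{g-1}$, which has codimension $g-1$. For $h\ge2$, the locus $\theta^h_{\rm null}$ is therefore nonempty and has codimension at most $\min\{e_h,g-1\}$. The statement about purity follows, because no component has codimension greater than $e_h$.

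(3) For $3\le h\le g$, let $Z_h$ be a component of $\theta_{\rm null}^h$ containing $\mathcal J_g\cap\theta_{\rm null}$. Then $Z_h\not\subset\theta^0_{\rm null}$. Also $Z_h$ contains all hyperelliptic Jacobians, some of which have endomorphism ring $\mathbb Z$ [Za]. So $Z_h$ satisfies the hypotheses of part (2), and it has codimension $e_h$.

If $Z_h$ were contained in $\theta_{\rm null}^{h-1}$, it would be a component of that locus. Part (2) would then give it codimension $e_{h-1}>e_h$. Hence $\theta_{\rm null}^{h-1}\ne\theta^h_{\rm null}$.

Finally, apply the three cases above with $h=1$. We have $e_1\ge g$, and Lemma 4.3 excludes codimension $g-1$ in the first case. So $\operatorname{codim}\theta^1_{\rm null}\ge g>\operatorname{codim}\theta^2_{\rm null}$. ∎

## 6. Jacobians with a vanishing theta-null

Let $C$ be a smooth curve of genus $g\ge4$, with a theta characteristic $\kappa$ such that $h^0(\kappa)=2$. Let $\vartheta(z)=\theta[\epsilon](\tau_0,z)$ be the corresponding theta function.

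**Proposition 6.1.** The Hessian of $\vartheta$ at $0$ has rank three. Let $K$ be its kernel. If $\kappa$ has no base points, there is a nondegenerate quadratic form $b$ on $K$ such that
$$\vartheta|_K=b^2+(\text{terms of order at least }5).$$

The first assertion, and the use of a determinantal equation, are due to Kempf [Ke]. The skew-symmetry in Step 2 below is the one underlying the invariance of the parity of theta characteristics [Mu].

*Proof. Step 1: a local equation.* Represent $H^1(C,\mathcal O_C)$ by antiholomorphic one-forms $\alpha$. Let $\kappa_\alpha$ be the smooth line bundle underlying $\kappa$, with holomorphic structure $\bar\partial+\alpha$. By Riemann's theorem, under a linear identification $H^1(C,\mathcal O_C)=\mathbb C^g$, the function $\vartheta$ is a reduced equation of the set $\{\alpha:h^0(\kappa_\alpha)>0\}$.

The product of a smooth section of $\kappa$ and a $\kappa$-valued $(0,1)$-form is a $(1,1)$-form. For smooth sections $\sigma,\sigma'$ of $\kappa$, Stokes' theorem gives
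$$\int_C\sigma\,\bar\partial\sigma'=-\int_C\sigma'\,\bar\partial\sigma. \tag{4}$$
Let $s_1,s_2$ be a basis of $H^0(\kappa)$. By Serre duality, a $\kappa$-valued $(0,1)$-form $\eta$ is $\bar\partial$-exact if and only if $\int s_1\eta=\int s_2\eta=0$.

Hodge theory provides an operator $\Gamma$ from such forms to sections of $\kappa$, with $\bar\partial\Gamma\eta=\eta$ whenever $\eta$ is exact. It preserves smoothness and is bounded from $L^2$ to the Sobolev space $W^{1,2}$. For small $\alpha$, the operator $1+\Gamma\alpha$ is invertible on $W^{1,2}$, and its inverse depends holomorphically on $\alpha$.

A section $\sigma$ satisfies $(\bar\partial+\alpha)\sigma=0$ if and only if $\alpha\sigma$ is exact and $(1+\Gamma\alpha)\sigma$ is holomorphic. So, for small $\alpha$, we have $h^0(\kappa_\alpha)>0$ if and only if $\det M(\alpha)=0$, where
$$M_{ij}(\alpha)=\int_C s_i\,\alpha\,(1+\Gamma\alpha)^{-1}s_j\qquad(i,j=1,2).$$

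The linear part of $M_{ij}$ is $\int s_is_j\alpha$. The differentials $s_1^2,s_1s_2,s_2^2$ are linearly independent, because $s_1/s_2$ is nonconstant. Hence $\det M$ begins with a quadratic form of rank three, whose kernel is
$$K=\Big\{\alpha:\int s_is_j\alpha=0\text{ for all }i,j\Big\}.$$
In particular $\det M$ is reduced at $0$, so it equals $\vartheta$ up to a unit.

*Step 2: restriction to $K$.* For $\alpha\in K$, the forms $\alpha s_j$ are exact. Put $\sigma_j=-\Gamma(\alpha s_j)$, so that $\bar\partial\sigma_j=-\alpha s_j$. On $K$ the linear part of $M$ vanishes, and its quadratic part is
$$M^{(2)}_{ij}(\alpha)=\int s_i\,\alpha\,\sigma_j=-\int\sigma_j\,\bar\partial\sigma_i .$$
By (4), this matrix is skew-symmetric.

The $(1,0)$-form $\omega_\alpha=s_1\sigma_2-s_2\sigma_1$ satisfies $\bar\partial\omega_\alpha=0$, so it is a holomorphic differential. Define a bilinear form on $K$ by
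$$B(\alpha,\alpha')=\int\alpha'\,\omega_\alpha .$$
Let $\sigma'_j$ be the sections attached to $\alpha'$. By (4),
$$B(\alpha,\alpha')=\int\big(\sigma_1\bar\partial\sigma_2'-\sigma_2\bar\partial\sigma_1'\big)=\int\big(\sigma_1\bar\partial\sigma_2'+\sigma_1'\bar\partial\sigma_2\big).$$
So $B$ is symmetric. Moreover $B(\alpha,\alpha)=M^{(2)}_{12}-M^{(2)}_{21}=2M^{(2)}_{12}$. Therefore
$$\det M(\alpha)=\tfrac14B(\alpha,\alpha)^2+O(|\alpha|^5)\qquad(\alpha\in K).$$

*Step 3: $B$ is nondegenerate.* Suppose that $B(\alpha,\cdot)=0$ on $K$. Then $\omega_\alpha$ annihilates $K$, so by Serre duality it lies in the span of the $s_is_j$. We can therefore write $\omega_\alpha=s_1r_2-s_2r_1$ with $r_1,r_2\in H^0(\kappa)$. This gives
$$s_1(\sigma_2-r_2)=s_2(\sigma_1-r_1).$$
Since $s_1$ and $s_2$ have no common zero, there is a smooth function $\varphi$ on $C$ with $\sigma_j-r_j=\varphi s_j$ for $j=1,2$. Applying $\bar\partial$ gives $\alpha=-\bar\partial\varphi$. So $\alpha=0$ in $H^1(C,\mathcal O_C)$.

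The proposition follows, with $b$ a nonzero constant multiple of $B(\alpha,\alpha)$. ∎

**Proof of Theorem B.** Choose linear coordinates $x_1,x_2,x_3,w_1,\dots,w_{g-3}$ on $\mathbb C^g$ such that $K=\{x=0\}$ and $b=\sum w_i^2$. In these coordinates, write the Hessian of $\theta[\epsilon](\tau,\cdot)$ at $0$ in blocks as
$$\begin{pmatrix}H_{11}&H_{12}\\H_{12}^t&H_{22}\end{pmatrix}.$$
At $\tau_0$, the $3\times3$ block $H_{11}$ is invertible, while $H_{12}$ and $H_{22}$ vanish. Near $\tau_0$, put
$$t=\theta[\epsilon](\tau,0),\qquad S=H_{22}-H_{12}^tH_{11}^{-1}H_{12}.$$
Row and column operations show that the $(h+1)$-minors of the Hessian generate the same ideal as the $(h-2)$-minors of $S$. Hence $T_\epsilon^h=\{t=0,\ \operatorname{rk}S\le h-3\}$.

We claim that $(t,S)$ is a submersion at $\tau_0$. At that point $dS=dH_{22}$. By (1), the tangent vectors to $\mathbb H_g$ act on $\theta[\epsilon]$ as the homogeneous second-order operators $\Delta$ in $z$ with constant coefficients, and every such operator occurs. In these terms,
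$$dt(\Delta)=\Delta\vartheta(0),\qquad dS(\Delta)=\big(\partial_{w_i}\partial_{w_j}\Delta\vartheta(0)\big)_{i,j}.$$
The Hessian of $\vartheta$ is nonzero, so $dt\ne0$.

Now take $\Delta_a=\sum a_{ij}\partial_{w_i}\partial_{w_j}$ with $a\in\operatorname{Sym}_{g-3}$. Both expressions then depend only on $\vartheta|_K$. We have $\Delta_a(b^2)=8\,w^taw+4(\operatorname{tr}a)\,b$, so Proposition 6.1 gives
$$dt(\Delta_a)=0,\qquad dS(\Delta_a)=16\,a+8(\operatorname{tr}a)\,I .$$
If the last matrix vanishes, taking traces gives $\operatorname{tr}a=0$, and then $a=0$. So $dS$ maps $\ker dt$ onto $\operatorname{Sym}_{g-3}$, which proves the claim.

We can thus complete $(t,S)$ to a coordinate system by adding $n-1-\binom{g-2}2=3g-4$ functions $u$. In particular, $T_\epsilon^3$ is smooth of dimension $3g-4$ at $\tau_0$.

Next, $C$ is not hyperelliptic. Indeed, on a hyperelliptic curve a complete special pencil without base points has degree $2$, whereas $\deg\kappa=g-1\ge3$. By the local Torelli theorem, the period matrices of small deformations of $C$ form a smooth germ $J$ of dimension $3g-3$ at $\tau_0$.

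On $J\cap\{t=0\}$, the deformed theta characteristic has $h^0=2$, by semicontinuity and parity. The first assertion of Proposition 6.1 then gives $J\cap\{t=0\}\subset T^3_\epsilon$. The left side has dimension at least $3g-4$, so the two germs are equal. Hence every point of $T^3_\epsilon$ near $\tau_0$ is the period matrix of a curve.

Finally, take $C$ general as in (T). No other even theta constant vanishes at $\tau_0$, so $\pi^{-1}(\theta^3_{\rm null})=T_\epsilon^3$ near $\tau_0$. Thus $\theta_{\rm null}^3$ has dimension $3g-4$ at a general point of $\mathcal J_g\cap\theta_{\rm null}$. The latter is irreducible of the same dimension, so its closure is an irreducible component of $\theta^3_{\rm null}$. ∎
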